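# Semiclassical asymptotics of orthogonal polynomials for arbitrary Jacobi operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ be the orthonormal polynomials of a measure $d\rho=\tau\,d\lambda+d\rho_s$ on the real line. We find when they have asymptotics of Hermite type, $\sqrt{\pi\tau}\,P_n=A_n(\sin\vartheta_n+o(1))$ in measure, with amplitudes $A_n$ independent of $\lambda$ and equidistributed phases $\vartheta_n$. This happens if and only if the moment problem is determinate and $\tau>0$ almost everywhere. No regularity of the tails or of the recurrence coefficients is required, and no Szegő condition. Up to a constant, the phase is $\pi$ times the integral of the Christoffel–Darboux kernel. The formula holds in the mean, and uniformly on compact subsets of intervals where the measure has a positive Dini continuous density. We also obtain strong asymptotics in the complex plane and a strong Szegő theorem for Hankel determinants.

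These results rest on one inequality, valid with an absolute constant for every measure and every degree. It gives a semiclassical formula on the absolutely continuous spectrum of any self-adjoint Jacobi operator. We work this formula out for all compact perturbations of the free operator and of operators with regularly increasing coefficients.

## 1. Overview

### 1.1. Orthogonal polynomials and Jacobi operators

Let $\rho$ be a probability measure on $\mathbb R$ with infinite support and finite moments. We write
$$d\rho(\lambda)=\tau(\lambda)\,d\lambda+d\rho_s(\lambda),\qquad \Sigma=\{\lambda:\tau(\lambda)>0\},$$
where $\rho_s$ is singular. The orthonormal polynomials obey
$$a_{n-1}P_{n-1}(z)+b_nP_n(z)+a_nP_{n+1}(z)=zP_n(z),\qquad P_{-1}=0,\quad P_0=1,$$
with $a_n>0$ and $b_n\in\mathbb R$. Equivalently, $\mathcal JP=zP$ for the Jacobi matrix $\mathcal J$ with these entries. The polynomials of the second kind are fixed by $\mathcal JQ=zQ+e_0$ and $Q_0=0$.

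The measure is *determinate* if no other measure has the same moments. We use the following classical facts [2]. Determinacy is equivalent to the essential self-adjointness of $\mathcal J$ on finite sequences. It is also equivalent to the divergence of $\sum|P_k(z)|^2$ for one, and then every, non-real $z$. In this case the $P_n$ form a basis of $L^2(\rho)$. In the indeterminate case, $\sum|P_k(z)|^2$ and $\sum|Q_k(z)|^2$ converge locally uniformly in $\mathbb C$.

Our formulas are stated in terms of
$$K_n(\lambda,t)=\sum_{k=0}^nP_k(\lambda)P_k(t),\qquad d\nu_n(\lambda)=K_n(\lambda,\lambda)\,d\rho(\lambda),\qquad N_n(\lambda)=\nu_n((-\infty,\lambda]).$$
In the determinate case, $N_n(\lambda)$ is the trace over the sites $0,\dots,n$ of the spectral projection of the Jacobi operator.

### 1.2. Asymptotics of orthogonal polynomials. Bounded coefficients

For measures on $[-1,1]$, Szegő's condition gives oscillating asymptotics of $P_n$ in the mean, and Bernstein's smoothness condition makes them uniform [24, Chapter 12]. If one only knows that $\tau>0$ a.e. on $[-1,1]$, then Rakhmanov's theorem [20] yields
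$$a_n\to1/2,\qquad b_n\to0. \tag{1.1}$$
Máté, Nevai and Totik [18] found weak limits and the amplitude of the oscillations in this class. The classical phase, however, involves the conjugate function of $\log\tau$, which need not exist here.

Starting from the coefficients, one obtains oscillating asymptotics if (1.1) is supplemented by bounded variation [17]. An averaged version holds under conditions of Hilbert–Schmidt type [8].

### 1.3. Asymptotics of orthogonal polynomials. Unbounded coefficients

On the whole axis, strong asymptotics are known for exponential weights whose logarithms satisfy global conditions such as analyticity or convexity [9, 15, 21]. They are also known for coefficients satisfying conditions of bounded variation type [3, 12, 23, 26].

Our starting point is the paper of Yafaev [26]. Put $\alpha_n=(2\sqrt{a_{n-1}a_n})^{-1}$ and $\beta_n=-\alpha_nb_n$, and suppose that
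$$\begin{gathered}a_n\to\infty,\qquad \sum a_n^{-1}=\infty,\qquad \beta_n\to\beta\in(-1,1),\\ \sum\Big(|\alpha_{n+1}-\alpha_n|+|\beta_{n+1}-\beta_n|+\Big|\frac{a_n}{\sqrt{a_{n-1}a_{n+1}}}-1\Big|\Big)<\infty.\end{gathered}\tag{1.2}$$
It is shown in [26] that $\tau$ is then positive and continuous, and that
$$\sqrt{\pi\tau(\lambda)}\,P_n(\lambda)=A_n\big(\sin\vartheta_n(\lambda)+o(1)\big),\tag{1.3}$$
where $A_n^{-2}=a_n\sqrt{1-\beta^2}$ and $\vartheta_n$ is a Liouville–Green phase. In [25] Yafaev proved that, whenever a formula of this kind holds with a sufficiently regular phase and a small remainder, its amplitude and phase satisfy universal relations. This raises the question of which measures admit such a formula at all.

Two kinds of results are available without regularity at infinity. López Lagomasino [16] obtained relative asymptotics for almost everywhere positive densities. Eichinger, Lukić and Simanek [11] proved that, for every determinate measure and a.e. $\lambda\in\Sigma$, the kernel $K_n$ converges to the sine kernel on the scale of the spacing of zeros near $\lambda$. We are concerned with $P_n$ itself on fixed sets, which contain an unbounded number of oscillations.

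### 1.4. Objective and structure of the paper

For $z\in\mathbb C_+=\{\operatorname{Im}z>0\}$, set
$$d\omega_z(\lambda)=\frac{\operatorname{Im}z\,d\lambda}{\pi|\lambda-z|^2},\qquad \omega=\omega_i.$$
Convergence *in measure* refers to $\omega$. It is the same as convergence in Lebesgue measure on bounded sets.

We say that real functions $\vartheta_n$ *oscillate* on a set $E$ if $e^{2ik\vartheta_n}\to0$ weak-$*$ in $L^\infty(E)$ for every $k\ge1$. This means that they become equidistributed modulo $\pi$.

An open interval $I$ is a *Dini interval* if $\rho_s(I)=0$, the density $\tau$ is positive on $I$, and its modulus of continuity $\varpi$ on each compact subinterval satisfies $\int_0^1\varpi(t)t^{-1}dt<\infty$.

**Theorem 1.1.** *The following conditions are equivalent.*

(a) *Relation (1.3) holds, with a remainder tending to zero in measure on $\mathbb R$, for some numbers $A_n>0$ and some phases $\vartheta_n$ oscillating on $\mathbb R$.*

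(b) *The measure $\rho$ is determinate and $\tau>0$ almost everywhere.*

*Under these conditions, the constants $A_n>0$ and $\delta_n\in\mathbb R$ defined in (2.8) satisfy*
$$\int_{-\infty}^\infty\Big|A_n^{-1}\sqrt{\pi\tau(\lambda)}\,P_n(\lambda)-\sin\big(\pi N_n(\lambda)+\delta_n\big)\Big|^2\frac{d\lambda}{1+\lambda^2}\to0.\tag{1.4}$$
*The expression under the modulus tends to zero uniformly on compact subsets of every Dini interval. Moreover, $A_n\to0$ and, locally uniformly in $\lambda$,*
$$\pi\big(N_n(\lambda)-N_n(0)\big)=T_n(\lambda+o(1)),\qquad T_n:=\tfrac12\sum_{k=0}^nA_k^2\to\infty.\tag{1.5}$$

For example, the theorem applies to $\tau=g(\lambda)e^{-|\lambda|}$ with any bounded measurable $g>0$, together with any singular part having an exponential moment. If $A_n\sim cn^{-p}$ with $p<1/2$, then (1.5) gives both universal relations of [25].

In Sect. 2 we derive an exact amplitude–phase representation. Sect. 3 contains the basic inequality, Theorem 3.4. Its consequences for an arbitrary determinate measure are collected in Theorem 4.4. In Sect. 5 we prove Theorem 1.1 and treat complex $z$, the kernels $K_n$ and Hankel determinants. Sect. 6 deals with condition (1.1) and with compact perturbations of (1.2).

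## 2. Scheme of the approach

In this section and the next one, $\rho$ need not be determinate.

### 2.1. Standard relations

For $z\in\mathbb C_+$, define the Weyl function and the Weyl solution by
$$m(z)=\int\frac{d\rho(t)}{t-z},\qquad f_n(z)=\int\frac{P_n(t)\,d\rho(t)}{t-z}=Q_n(z)+m(z)P_n(z).$$
Values at real points always mean limits from $\mathbb C_+$. In particular, $\operatorname{Im}m(\lambda)=\pi\tau(\lambda)$ a.e.

We have the Wronskian identity $a_n(P_nQ_{n+1}-P_{n+1}Q_n)=1$. For $u=Q+\kappa P$ with $\kappa\in\mathbb C$, summation of the recurrence gives
$$a_n\operatorname{Im}(u_{n+1}\bar u_n)=\operatorname{Im}z\sum_{k=0}^n|u_k|^2-\operatorname{Im}\kappa,\qquad a_n\operatorname{Im}(P_{n+1}\bar P_n)=\operatorname{Im}z\sum_{k=0}^n|P_k|^2.\tag{2.1}$$

The function $g_n(t)=(t-z)^{-1}-\sum_{k\le n}f_k(z)P_k(t)$ is a non-zero element of $L^2(\rho)$, because the support is infinite. Its squared norm is $\operatorname{Im}m(z)/\operatorname{Im}z-\sum_{k\le n}|f_k(z)|^2$. Hence (2.1) yields
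$$-a_n\operatorname{Im}(f_{n+1}\bar f_n)=\operatorname{Im}z\,\|g_n\|^2>0.$$
Thus $f_n(z)\neq0$, and both functions
$$M_n=-a_nf_{n+1}/f_n,\qquad L_n=a_nP_{n+1}/P_n$$
map $\mathbb C_+$ into itself. By orthogonality and the Wronskian identity,
$$\int\frac{P_n(t)^2\,d\rho(t)}{t-z}=P_n(z)f_n(z)=-\frac1{M_n(z)+L_n(z)}.\tag{2.2}$$

The Christoffel–Darboux formula for the pair $P(t)$, $f(z)$ reads
$$f_n(z)\big(a_nP_{n+1}(t)+M_n(z)P_n(t)\big)=-(t-z)g_n(t).$$
Since $|f_n|^2\operatorname{Im}M_n=\operatorname{Im}z\,\|g_n\|^2$, it follows that
$$\int\big|a_nP_{n+1}(t)+M_n(z)P_n(t)\big|^2\frac{d\rho(t)}{|t-z|^2}=\frac{\operatorname{Im}M_n(z)}{\operatorname{Im}z}.\tag{2.3}$$

### 2.2. Amplitude and phase

We remove the rapid oscillations of $f_n$ by a multiplicative substitution. Put
$$\Lambda_n(z)=\int\log(t-z)\,d\nu_n(t),\qquad H_n(z)=\log f_n(z)+\Lambda_n(z).$$
Here $\arg(t-z)\in(-\pi,0)$, and any branch of $\log f_n$ may be taken. The function $e^{-\Lambda_n}$ replaces the Liouville–Green Ansatz.

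**Lemma 2.1.** *For $z\in\mathbb C_+$,*
$$H_n'=-\frac{M_n'}{M_n+L_n},\qquad\text{and hence}\qquad |H_n'|\le\frac{|M_n'|}{\operatorname{Im}M_n}.\tag{2.4}$$

*Proof.* Differentiating $(\mathcal J-z)f=e_0$, we get $(\mathcal J-z)f'=f$. Multiply by $P_k$, sum over $k\le n$, and use $(\mathcal J-z)P=0$. This gives
$$\sum_{k=0}^nP_kf_k=a_n(P_nf_{n+1}'-P_{n+1}f_n')=-M_n'P_nf_n-(M_n+L_n)P_nf_n'.$$
By (2.2), the left-hand side is $-\Lambda_n'$ and the right-hand side is $M_n'/(M_n+L_n)+f_n'/f_n$. This proves the identity. The inequality holds because $\operatorname{Im}L_n>0$. ∎

The functions $P_nf_n$ and $-\Lambda_n$ have positive imaginary parts, so $H_n$ has finite non-tangential limits a.e. For a.e. $\lambda$ we have
$$\Lambda_n(\lambda)=\int\log|t-\lambda|\,d\nu_n(t)-i\pi N_n(\lambda).$$
On $\Sigma$, formula (2.1) gives $|f_n|^2\operatorname{Im}M_n=\pi\tau$, while $\operatorname{Im}f_n=\pi\tau P_n$. Taking the argument and the modulus of $f_n=e^{H_n-\Lambda_n}$, we obtain the following representation.

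**Proposition 2.2.** *For a.e. $\lambda\in\Sigma$, the number $\pi N_n(\lambda)+\operatorname{Im}H_n(\lambda)$ is an argument of $f_n(\lambda)$, and*
$$\sqrt{\pi\tau(\lambda)}\,P_n(\lambda)=\big(\operatorname{Im}M_n(\lambda)\big)^{-1/2}\sin\big(\pi N_n(\lambda)+\operatorname{Im}H_n(\lambda)\big),\tag{2.5}$$
$$\log(\pi\tau(\lambda))+2\int\log|t-\lambda|\,d\nu_n(t)=\log\operatorname{Im}M_n(\lambda)+2\operatorname{Re}H_n(\lambda).\tag{2.6}$$

Accordingly, we define the amplitude and the phase shift at a point $z\in\mathbb C_+$ by
$$A_n(z)=(\operatorname{Im}M_n(z))^{-1/2},\qquad\delta_n(z)=\operatorname{Im}H_n(z),\tag{2.7}$$
and we abbreviate
$$A_n=A_n(i),\qquad\delta_n=\delta_n(i).\tag{2.8}$$

### 2.3. Main steps

Identity (2.5) becomes an asymptotic formula once we know that $M_n$ and $H_n$ vary slowly, uniformly in $n$. We show this in three steps.

A. The hyperbolic mean oscillation of $M_n$ is at most twice that of $m$.

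B. Formula (2.4) contains no derivative of the rapidly oscillating function $L_n$. This allows us to pass the estimate on to $H_n$.

C. As a result, convergence of $M_n$ and $H_n$ in $\mathbb C_+$ implies convergence of their boundary values on $\Sigma$. It then remains to find the limits in $\mathbb C_+$.

## 3. Estimates uniform in the degree

### 3.1. The amplitude

Let $d(u,v)=|u-v|/|u-\bar v|$ be the pseudo-hyperbolic distance in $\mathbb C_+$. It is invariant under Möbius maps from $SL(2,\mathbb R)$. We allow real $u$, in which case $d(u,v)=1$. The oscillation of the Weyl function is measured by
$$\varepsilon(z)=\Big(\int d\big(m(\lambda),m(z)\big)^2d\omega_z(\lambda)\Big)^{1/2}\le1.$$
Almost every $x\in\Sigma$ is a point of approximate continuity of $m(\lambda)$ at which $m(x+iy)\to m(x)\in\mathbb C_+$. Therefore
$$\lim_{y\to0}\varepsilon(x+iy)=0\quad\text{for a.e. }x\in\Sigma.\tag{3.1}$$

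For $c\in\mathbb C_+$, consider the solution $u=Q+\bar cP$ and set $L_n^c=a_nu_{n+1}/u_n$. By (2.1),
$$|u_n|^2\operatorname{Im}L_n^c\ge\operatorname{Im}c>0,\qquad\operatorname{Im}z\ge0.\tag{3.2}$$

**Lemma 3.1.** *Let $\mu,c\in\mathbb C_+$. The functions*
$$r=\frac{M_n-\mu}{M_n-\bar\mu},\qquad s^c=\frac{L_n^c+\bar\mu}{L_n^c+\mu}$$
*are analytic and bounded by $1$ in $\mathbb C_+$. For a.e. $\lambda\in\mathbb R$,*
$$\big|r(\lambda)-\overline{s^c(\lambda)}\big|\le2\,d(m(\lambda),c).\tag{3.3}$$

*Proof.* The first assertion holds because $M_n$ and $L_n^c$ take values in $\mathbb C_+$. For real $\lambda$, the map
$$\Phi(v)=-a_n\frac{Q_{n+1}(\lambda)+vP_{n+1}(\lambda)}{Q_n(\lambda)+vP_n(\lambda)}$$
has real coefficients and determinant $1$. We have $M_n(\lambda)=\Phi(m(\lambda))$ and $-\overline{L^c_n(\lambda)}=\Phi(c)$. The Cayley transform $v\mapsto(v-\mu)/(v-\bar\mu)$ sends these two points to $r$ and $\overline{s^c}$. So on $\Sigma$ the invariance of $d$ gives
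$$|r-\overline{s^c}|=|1-rs^c|\,d(m,c).$$
Off $\Sigma$, the right-hand side of (3.3) equals $2$ a.e. ∎

**Lemma 3.2.** *For all $n$ and $z\in\mathbb C_+$,*
$$\int d\big(M_n(\lambda),M_n(z)\big)^2d\omega_z(\lambda)\le4\varepsilon(z)^2,\qquad \frac{|M_n'(z)|}{\operatorname{Im}M_n(z)}\le\frac{2\varepsilon(z)}{\operatorname{Im}z}.\tag{3.4}$$

*Proof.* Take $\mu=M_n(z)$ and $c=m(z)$ in Lemma 3.1. Then $|r|=d(M_n,M_n(z))$ and $r(z)=0$. Hence
$$\int rs^c\,d\omega_z=r(z)s^c(z)=0,$$
so $r$ and $\overline{s^c}$ are orthogonal in $L^2(\omega_z)$. In the norm of this space,
$$\|r\|\le\|r-\overline{s^c}\|\le2\varepsilon(z).$$
For the second inequality, map $\mathbb C_+$ onto the unit disc with $z\mapsto0$ and estimate the first Taylor coefficient of $r$. This gives $2\operatorname{Im}z\,|r'(z)|\le\|r\|$, and $2|r'(z)|=|M_n'(z)|/\operatorname{Im}M_n(z)$. ∎

### 3.2. The phase shift

The function $\varepsilon(x+iy)/y$ need not be integrable at $y=0$, so we cannot estimate $H_n$ by integrating its derivative. We use a superharmonic function instead.

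**Lemma 3.3.** *For all $n$ and $z\in\mathbb C_+$,*
$$\int\min\{1,|H_n(\lambda)-H_n(z)|^2\}\,d\omega_z(\lambda)\le52\,\varepsilon(z)^2.$$

*Proof.* Let $r$ be as in the preceding proof, and put $h=H_n-H_n(z)$. Throughout $\mathbb C_+$, estimate (2.4) can be written as
$$|h'|\le\frac{2|r'|}{1-|r|^2}.$$
On the set $\{|r|<1/2\}$ this gives $|h'|^2\le8|r'|^2$, so $|h|^2-8|r|^2$ is superharmonic there. Consider
$$U=\min\{1,\,|h|^2+5|r|^2\}-13|r|^2.$$
On $\{|r|<1/2\}$ it is the minimum of the superharmonic functions $1-13|r|^2$ and $|h|^2-8|r|^2$. On $\{5|r|^2>1\}$ it equals $1-13|r|^2$. These two open sets cover $\mathbb C_+$, so $U$ is superharmonic in $\mathbb C_+$.

The function $U$ is also bounded and has non-tangential limits a.e. Therefore $\int U\,d\omega_z\le U(z)=0$, and
$$\int\min\{1,|h|^2\}\,d\omega_z\le13\|r\|^2\le52\,\varepsilon(z)^2.\qquad∎$$

### 3.3. The basic inequality

**Theorem 3.4.** *For every measure $\rho$, every $n\ge0$ and every $z\in\mathbb C_+$,*
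$$\int\min\Big\{1,\Big|\frac{\sqrt{\pi\tau(\lambda)}\,P_n(\lambda)}{A_n(z)}-\sin\big(\pi N_n(\lambda)+\delta_n(z)\big)\Big|^2\Big\}\,d\omega_z(\lambda)\le136\,\varepsilon(z)^2.$$
*For a.e. $x\in\Sigma$, the left-hand side with $z=x+iy$ therefore tends to zero as $y\to0$, uniformly in $n$.*

*Proof.* We keep the notation $r,h$. If $|r(\lambda)|\le1/2$, then $\lambda\in\Sigma$ up to a null set, and
$$\Big(\frac{\operatorname{Im}M_n(z)}{\operatorname{Im}M_n(\lambda)}\Big)^{1/2}=\frac{|1-r|}{\sqrt{1-|r|^2}}$$
differs from $1$ by at most $2|r|$. By (2.5), the integrand is then at most $8|r|^2+2\min\{1,|h|^2\}$. The same bound is trivial where $|r|>1/2$. Now apply Lemmas 3.2 and 3.3, and then (3.1). ∎

## 4. Asymptotics on the absolutely continuous spectrum

### 4.1. From the half-plane to the boundary

We normalize our functions at the point $i$:
$$\widetilde M_n=A_n^2\big(M_n-\operatorname{Re}M_n(i)\big),\qquad \widetilde H_n=H_n-H_n(i),\qquad X_n=(\widetilde M_n,\widetilde H_n).$$
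The functions $X_n$ take values in $\mathcal X=\mathbb C_+\times\mathbb C$. We give this space the complete metric
$$D\big((u,h),(u',h')\big)=d(u,u')+\min\{1,|h-h'|\}.$$
We have $X_n(i)=(i,0)$, and $|\widetilde H_n'(z)|\le2/\operatorname{Im}z$ by (2.4) and (3.4). By Montel's theorem, every subsequence of $(X_n)$ has a further subsequence converging locally uniformly to some $X:\mathbb C_+\to\mathcal X$. Lemmas 3.2 and 3.3 show that
$$\int_\Sigma D\big(X_n(\lambda),X_n(z)\big)\,d\omega_z(\lambda)\le10\,\varepsilon(z).\tag{4.1}$$

**Lemma 4.1.** *Suppose that $X_n\to X$ locally uniformly in $\mathbb C_+$ along some sequence. Then $X(\lambda)=\lim_{y\to0}X(\lambda+iy)$ exists in $\mathcal X$ for a.e. $\lambda\in\Sigma$. Along the same sequence, $X_n\to X$ in measure on $\Sigma$.*

*Proof.* Let $E\subset\Sigma$ be bounded, and put $\varphi(\lambda)=D(X_n(\lambda),X_l(\lambda))\le2$. By (4.1),
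$$\int_E\varphi\,d\omega_z\le20\,\varepsilon(z)+D(X_n(z),X_l(z)).$$
Set $z=x+iy$ and integrate over $x\in E$. Since the Poisson kernel is symmetric, the left-hand side becomes $\int_E\varphi(\lambda)\,\omega_{\lambda+iy}(E)\,d\lambda$. Hence
$$\int_E\varphi\,d\lambda\le\int_E\Big(2\big(1-\omega_{x+iy}(E)\big)+20\,\varepsilon(x+iy)+D\big(X_n(x+iy),X_l(x+iy)\big)\Big)dx.$$
Let first $n,l\to\infty$ and then $y\to0$. In view of (3.1), the right-hand side tends to zero. So $X_n$ converges in measure on $\Sigma$ to a function $X^*$ with values in $\mathcal X$.

Passing to the limit in (4.1), we get
$$\int_\Sigma D(X^*(\lambda),X(z))\,d\omega_z(\lambda)\le10\,\varepsilon(z).$$
Let $x$ be a density point of $\Sigma$ at which $X^*$ is approximately continuous and (3.1) holds. The last inequality then forces $X(x+iy)\to X^*(x)$. ∎

**Lemma 4.2.** *On a Dini interval $I$, the functions $X_n$ are continuous, and the convergence in Lemma 4.1 is uniform on compact subsets.*

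*Proof.* Fix a compact interval $\Delta\subset I$, and let $z=x+iy$ with $x\in\Delta$ and $0<y\le1$. Then $\operatorname{Im}m(z)$ is bounded below, so
$$d(m(\lambda),m(z))\le C\min\{1,|m(\lambda)-m(z)|\}.$$
Choose $\chi\in C_0^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $\Delta$. Write $m=m_1+m_2$, where $m_1$ is the Stieltjes transform of $\chi\tau\,d\lambda$.

The function $m_2$ is analytic near $\Delta$. Its contribution to $\varepsilon(z)$ is therefore at most
$$C\Big(\int\min\{1,|\lambda-z|^2\}\,d\omega_z\Big)^{1/2}\le C\sqrt y.$$

The function $m_1$ has bounded imaginary part, with boundary values $\pi\chi\tau$. Let $\varpi$ be the modulus of continuity of $\chi\tau$ on $\mathbb R$. It is bounded and satisfies the Dini condition. In $L^2(\omega_z)$ we have
$$\|m_1-m_1(z)\|^2=2\|\operatorname{Im}m_1-\operatorname{Im}m_1(z)\|^2\le2\pi^2\int\varpi(|\lambda-x|)^2d\omega_z(\lambda).$$
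Splitting this integral dyadically, we obtain
$$\varepsilon(x+iy)\le e(y):=C\sqrt y+C\sum_{k\ge0}2^{-k/2}\varpi(2^ky).$$
Since $\int_0^1\varpi(2^ky)y^{-1}dy\le C(k+1)$, the integral $\int_0^1e(y)y^{-1}dy$ converges.

By (2.4) and (3.4), it follows that $X_n(x+iy)\to X_n(x)$ as $y\to0$, uniformly in $n$ and in $x\in\Delta$. Together with the locally uniform convergence in $\mathbb C_+$, this proves both assertions. ∎

By continuity, (2.5) holds at every point of a Dini interval.

### 4.2. Limit functions

From now on we take $\mu=M_n(i)$ in Lemma 3.1 and denote the resulting functions by $r_n$ and $s_n^c$. We also introduce $s_n$, defined like $s_n^c$ but with $L_n$ in place of $L_n^c$:
$$r_n=\frac{\widetilde M_n-i}{\widetilde M_n+i},\qquad s_n=\frac{L_n+\bar\mu}{L_n+\mu}.$$
Solving for $M_n$ and $L_n$, we find
$$M_n+L_n=\frac{2i}{A_n^2}\,\frac{1-r_ns_n}{(1-r_n)(1-s_n)},\qquad \overline{M_n}+L_n=\frac{2i}{A_n^2}\,\frac{s_n-\bar r_n}{(1-\bar r_n)(1-s_n)}.\tag{4.2}$$

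The next lemma is a form of the theorem of Breimesser–Pearson [6] and Remling [22]; see [1] for canonical systems. It follows quickly from Lemma 3.1.

**Lemma 4.3.** *Let $\rho$ be determinate. If $r_n\to r$ and $s_n\to s$ in $\mathbb C_+$ along some sequence, then $r=\bar s$ a.e. on $\Sigma$.*

*Proof.* The Wronskian identity gives $L_n^c-L_n=(u_nP_n)^{-1}$. By (2.1) and (3.2),
$$d(L_n^c,L_n)^2\le\frac{|L_n^c-L_n|^2}{4\operatorname{Im}L_n^c\operatorname{Im}L_n}\le\Big(4\operatorname{Im}c\,\operatorname{Im}z\sum_{k=0}^n|P_k(z)|^2\Big)^{-1}\to0.$$
Thus $s_n^c\to s$ in $\mathbb C_+$ for every $c$.

For uniformly bounded analytic functions, convergence in $\mathbb C_+$ implies weak-$*$ convergence of the boundary values. Inequality (3.3) is preserved under such limits, so $|r-\bar s|\le2d(m,c)$ a.e. It remains to let $c$ run through a countable dense subset of $\mathbb C_+$. ∎

### 4.3. Main result for general measures

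**Theorem 4.4.** *Let $\rho$ be determinate. Then the functions $\pi N_n$ oscillate on $\Sigma$. Every sequence of degrees tending to infinity has a subsequence along which $X_n\to(\widetilde M,\widetilde H)$ in $\mathbb C_+$. Along any such subsequence,*
$$A_n^{-1}\sqrt{\pi\tau(\lambda)}\,P_n(\lambda)=\big(\operatorname{Im}\widetilde M(\lambda)\big)^{-1/2}\sin\big(\pi N_n(\lambda)+\delta_n+\operatorname{Im}\widetilde H(\lambda)\big)+o(1)\tag{4.3}$$
*in measure on $\Sigma$, and uniformly on compact subsets of Dini intervals.*

*Proof.* Formula (4.3) follows from (2.5) and Lemmas 4.1 and 4.2.

It suffices to prove the oscillation along subsequences for which $X_n$ and $s_n$ converge in $\mathbb C_+$. By Lemmas 4.1 and 4.3, we have $r_n\to r$ in measure on $\Sigma$, with $|r|<1$ and $s=\bar r$ there. Put $\phi_n=\pi N_n+\operatorname{Im}H_n$. Since $P_n$ and $L_n$ are real on $\mathbb R$, formulas (2.2) and (4.2) give
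$$e^{2i\phi_n}=\frac{f_n}{\bar f_n}=\frac{\overline{M_n}+L_n}{M_n+L_n}=\frac{1-r}{1-\bar r}\,\frac{s_n-\bar r}{1-rs_n}+o(1)$$
in measure on $\Sigma$.

Fix $k\ge1$ and $q<1$. On the set $\{\lambda\in\Sigma:|r(\lambda)|\le q\}$, expand $\big((w-\bar r)/(1-rw)\big)^k$ in powers of $w$. The series converges uniformly in $\lambda$ and in $|w|\le1$. For each $j$, we have $s_n^j\to s^j=\bar r^{\,j}$ weak-$*$ on this set. So the weak-$*$ limit of the series at $w=s_n$ is its value at $w=\bar r$, which is zero.

Letting $q\to1$, we see that the $\phi_n$ oscillate on $\Sigma$. The same is true of $\pi N_n$, because $\phi_n-\pi N_n-\delta_n$ converges in measure and the $\delta_n$ are constants. ∎

Thus, for every determinate measure, all rapid oscillations of $P_n$ on $\Sigma$ are carried by the single function $N_n$.

## 5. Densities positive on the whole axis

In Sect. 5.1–5.3 we assume condition (b) of Theorem 1.1.

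### 5.1. Asymptotics on the real axis

**Lemma 5.1.** *We have $r_n\to0$, $s_n\to0$ and $X_n\to(i,0)$ locally uniformly in $\mathbb C_+$.*

*Proof.* Let $r,s$ be limits along a subsequence. By Lemma 4.3, the bounded harmonic function $r-\bar s$ has zero boundary values a.e., so it vanishes identically. Then $r$ is both analytic and antianalytic, and hence $r=r(i)=0$ and $s=0$. Thus $\widetilde M_n\to i$, and (2.4) shows that $H_n'\to0$. ∎

Consider the polynomials
$$E_n=A_n\big(a_nP_{n+1}+M_n(i)P_n\big).$$
On the real axis, $\operatorname{Im}E_n=P_n/A_n$. By (2.3),
$$\int|E_n(\lambda)|^2\frac{d\rho(\lambda)}{1+\lambda^2}=1.\tag{5.1}$$

**Theorem 5.2.** *We have*
$$\sqrt{\pi\tau}\,E_n+e^{-i(\pi N_n+\delta_n)}\to0\tag{5.2}$$
*in $L^2(\omega)$, and uniformly on compact subsets of Dini intervals. The contribution of $\rho_s$ to (5.1) tends to zero.*

*Proof.* We use the equalities $\pi\tau P_n=\operatorname{Im}f_n$ and $\pi\tau a_nP_{n+1}=-\operatorname{Im}(M_nf_n)$. With $\phi_n=\pi N_n+\operatorname{Im}H_n$, they give
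$$\sqrt{\pi\tau}\,E_n=(\operatorname{Im}\widetilde M_n)^{-1/2}\big(-\operatorname{Im}(\widetilde M_ne^{i\phi_n})+i\sin\phi_n\big).$$
By Lemmas 5.1, 4.1 and 4.2, relation (5.2) holds in measure, and locally uniformly on Dini intervals.

Put $v_n=\sqrt{\pi\tau}E_n$ and $w_n=-e^{-i(\pi N_n+\delta_n)}$. By (5.1), $\|v_n\|\le1$ in $L^2(\omega)$. So $v_n-w_n$ is bounded in $L^2(\omega)$ and tends to zero in measure; hence it tends to zero in $L^1(\omega)$. It follows that $\langle v_n,w_n\rangle\to1$ and
$$\|v_n-w_n\|^2\le2-2\operatorname{Re}\langle v_n,w_n\rangle\to0.$$
In particular $\|v_n\|\to1$, which proves the assertion about $\rho_s$. ∎

*Proof of Theorem 1.1 under condition (b).* The imaginary part of (5.2) gives (1.4) and its uniform version. The phases oscillate by Theorem 4.4, so (a) holds.

By (2.2), (4.2) and Lemma 5.1,
$$A_n^{-2}P_n(z)f_n(z)\to i/2\tag{5.3}$$
locally uniformly in $\mathbb C_+$. Since $|P_n(iy)f_n(iy)|\le1/y$, we get $\limsup A_n^2\le2/y$ for every $y>0$. Hence $A_n\to0$.

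Let $\Delta$ be a bounded interval of positive length. Theorem 5.2 and the oscillation of $\pi N_n$ give
$$A_n^{-2}\int_\Delta P_n^2\,d\rho\to\frac{|\Delta|}{2\pi}.$$
The $P_n$ form a basis, so $\sum_n\int_\Delta P_n^2\,d\rho=\dim L^2(\Delta;\rho)=\infty$. Therefore $T_n\to\infty$ and $\pi\nu_n(\Delta)/T_n\to|\Delta|$. This is (1.5). The convergence is locally uniform because $N_n$ is monotone. ∎

### 5.2. Asymptotics in the complex plane

We combine (5.3) with $f_n=e^{H_n-\Lambda_n}$, rewrite the relation $s_n\to0$ in terms of $L_n$, and apply Lemma 4.1 to (2.6). This gives three formulas.

**Theorem 5.3.** *Locally uniformly in $\mathbb C_+$,*
$$P_n(z)=\tfrac i2A_n^2\,e^{-H_n(i)}\exp\Big(\int\log(t-z)\,d\nu_n(t)\Big)(1+o(1)),$$
$$a_n\frac{P_{n+1}(z)}{P_n(z)}=-\overline{M_n(i)}+o(A_n^{-2}).$$
*With $\ell_n=2\operatorname{Re}H_n(i)-\log(\pi A_n^2)$, we have, in measure on $\mathbb R$,*
$$2\int\log|t-\lambda|\,d\nu_n(t)+\log\tau(\lambda)=\ell_n+o(1).\tag{5.4}$$

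The second formula is a version of Rakhmanov's ratio asymptotics on the whole axis. Relation (5.4) explains how the phase depends on the weight: $\nu_n$ satisfies the equilibrium equation in the external field $-\log\tau$, with an additive error $o(1)$. This holds even if $\log\tau$ is integrable on no interval.

### 5.3. Christoffel–Darboux kernels and Hankel determinants

The Christoffel–Darboux formula can be written as
$$(\lambda-t)K_n(\lambda,t)=\operatorname{Im}\big(\overline{E_n(\lambda)}E_n(t)\big).$$
Theorem 5.2 therefore gives a sine law at macroscopic distances, in which $A_n$ and $\delta_n$ no longer appear.

**Corollary 5.4.** *In $L^2(\omega\times\omega)$,*
$$\pi(\lambda-t)\sqrt{\tau(\lambda)\tau(t)}\,K_n(\lambda,t)-\sin\pi\big(N_n(\lambda)-N_n(t)\big)\to0.$$

Let $\mathcal D_n(\rho)=\det\big(\int\lambda^{j+k}d\rho\big)_{j,k=0}^n$.

**Theorem 5.5.** *For every real Lipschitz function $h$ with compact support,*
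$$\log\frac{\mathcal D_n(e^h\rho)}{\mathcal D_n(\rho)}=\int h\,d\nu_n+\frac1{8\pi^2}\iint\Big(\frac{h(\lambda)-h(t)}{\lambda-t}\Big)^2d\lambda\,dt+o(1).$$

*Proof.* For $0\le\gamma\le1$, set $\rho_\gamma=e^{\gamma h}\rho$ and $F_n(\gamma)=\log\mathcal D_n(\rho_\gamma)$. The sum $\sum_k|P_k(i)|^2$ is the supremum of $|p(i)|^2/\|p\|^2$ over non-zero polynomials $p$, and the norms of $L^2(\rho)$ and $L^2(\rho_\gamma)$ are equivalent. So each $\rho_\gamma$, after normalization, satisfies (b).

Let $K_n^\gamma$ be the kernel of $\rho_\gamma$. Differentiation of the determinant gives $F_n'(0)=\int h\,d\nu_n$ and
$$F_n''(\gamma)=\tfrac12\iint(h(\lambda)-h(t))^2K_n^\gamma(\lambda,t)^2\,d\rho_\gamma(\lambda)\,d\rho_\gamma(t).$$
This expression does not change when $\rho_\gamma$ is normalized.

The function
$$W(\lambda,t)=\Big(\frac{h(\lambda)-h(t)}{\lambda-t}\Big)^2(1+\lambda^2)(1+t^2)$$
is bounded. By (5.1), $0\le F_n''\le\frac12\sup W$. By Theorem 5.2, the singular part of $\rho_\gamma$ does not contribute in the limit. Corollary 5.4 and the oscillation of the phases, both applied to $\rho_\gamma$, now give
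$$F_n''(\gamma)\to\tfrac14\iint W\,d\omega\,d\omega.$$
It remains to use dominated convergence in the identity
$$F_n(1)-F_n(0)=F_n'(0)+\int_0^1(1-\gamma)F_n''(\gamma)\,d\gamma.\qquad∎$$

### 5.4. Necessity

We complete the proof of Theorem 1.1 by showing that (a) implies (b). Here $A_n$ and $\vartheta_n$ are any sequences satisfying (a).

On the set $\{\tau=0\}$ we have $\sin\vartheta_n\to0$, and so $\cos2\vartheta_n\to1$, in measure. Since the phases oscillate, this set has measure zero.

Suppose that $\rho$ is indeterminate. Variation of constants gives
$$P_n(z)=P_n(0)B_n(z)+Q_n(0)C_n(z),$$
where
$$B_n(z)=1-z\sum_{k<n}Q_k(0)P_k(z),\qquad C_n(z)=z\sum_{k<n}P_k(0)P_k(z).$$
These polynomials converge locally uniformly to entire functions $B$ and $C$. The limits are linearly independent, because $B(0)=1$, $C(0)=0$ and $C'(0)>0$.

Set $c_n=(P_n(0)^2+Q_n(0)^2)^{1/2}>0$. Along a subsequence, $P_n/c_n$ converges to a non-zero entire function, and $c_n/A_n$ has a limit in $[0,\infty]$. This limit is finite, since $\tau>0$ a.e. and the sine in (1.3) is bounded.

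Hence $\sin\vartheta_n$ converges in measure along the subsequence, and so does $\cos2\vartheta_n$. The limit of $\cos2\vartheta_n$ must equal its weak limit, which is zero. But then
$$\cos4\vartheta_n=2\cos^22\vartheta_n-1\to-1,$$
which contradicts the oscillation. ∎

## 6. Compact perturbations

We now impose conditions on the coefficients only, and $\Sigma$ may be arbitrary. Let $\rho$ be determinate, and let $J_{n+1}$ be the self-adjoint Jacobi operator on the sites $k\ge n+1$. The tail of $f(z)$ solves $(J_{n+1}-z)f=-a_nf_ne_{n+1}$. Therefore
$$M_n(z)=a_n^2\,m_{n+1}(z),\qquad m_{n+1}(z)=\langle(J_{n+1}-z)^{-1}e_{n+1},e_{n+1}\rangle.\tag{6.1}$$
We write $\zeta(z)=z-\sqrt{z^2-1}$, with $|\zeta|<1$ in $\mathbb C_+$. Then $\zeta(\cos\theta)=e^{-i\theta}$ for $0<\theta<\pi$.

### 6.1. Stabilizing coefficients

Under (1.1), we have $\Sigma\subset[-1,1]$ up to a null set.

**Theorem 6.1.** *Assume only (1.1), and let $\lambda=\cos\theta$. In measure on $\Sigma$,*
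$$\Big(\frac{\pi\tau(\lambda)\sin\theta}2\Big)^{1/2}P_n(\lambda)=\cos\Big(\pi\nu_n((\lambda,\infty))-\frac\theta2-\frac\pi4\Big)+o(1),\tag{6.2}$$
$$(a_0a_1\cdots a_{n-1})^2=4\pi\tau(\lambda)\exp\Big(2\int\log|t-\lambda|\,d\nu_n(t)\Big)(1+o(1)).\tag{6.3}$$
*Formula (6.2) is uniform on compact subsets of Dini intervals.*

*Proof.* The operators $J_{n+1}$, shifted to the origin, converge in norm to the free operator, whose Weyl function is $-2\zeta$. So $M_n\to-\zeta/2$ by (6.1). Under (1.1) we also have $P_n/P_{n+1}\to\zeta$ in $\mathbb C_+$ [19, Theorem 4.1.13], and hence $L_n\to(2\zeta)^{-1}$. Lemma 2.1 now gives
$$H_n'\to-\frac{\zeta}{2(z^2-1)}=-\frac12\big(\log(1-\zeta^2)\big)'.$$

By (2.2) and (6.1), $|H_n'|=|M_n'P_nf_n|\le C(\operatorname{Im}z)^{-3}$ uniformly in $n$. As $z\to i\infty$,
$$f_n(z)\sim-a_0\cdots a_{n-1}z^{-n-1},\qquad e^{\Lambda_n(z)}\sim(-z)^{n+1}.$$
Integrating $H_n'$ from infinity, we obtain
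$$e^{H_n(z)}=(-1)^na_0\cdots a_{n-1}\,(1-\zeta(z)^2)^{-1/2}(1+o(1)).$$

By Lemmas 4.1 and 4.2, this relation and $M_n\to-\zeta/2$ extend to the boundary. There we have $\operatorname{Im}M_n\to\frac12\sin\theta$ and $1-\zeta^2=2\sin\theta\,e^{i(\pi/2-\theta)}$. Substitute these values into (2.5) and (2.6), and use $N_n(\lambda)=n+1-\nu_n((\lambda,\infty))$. This gives (6.2) and (6.3). ∎

By Rakhmanov's theorem, Theorem 6.1 applies to every measure on $[-1,1]$ with $\tau>0$ a.e. It thus gives asymptotics of Bernstein–Szegő type, including the phase, without the Szegő condition.

### 6.2. Increasing coefficients

**Theorem 6.2.** *Let $a_n^0,b_n^0$ satisfy (1.2), and suppose that $a_n-a_n^0\to0$ and $b_n-b_n^0\to0$. Then the polynomials with coefficients $a_n,b_n$ satisfy*
$$\Big(\pi\tau(\lambda)\,a_n\sqrt{1-\beta^2}\Big)^{1/2}P_n(\lambda)=\sin\big(\pi N_n(\lambda)+\delta_n\big)+o(1)$$
*in measure on $\Sigma$, and uniformly on compact subsets of Dini intervals.*

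*Proof.* Both moment problems are determinate by Carleman's criterion. We use [26, Remark 3.5, Theorem 4.2 and Lemma 5.6]. They state that $a^0_{n+1}/a^0_n\to1$ and that, for $z\in\mathbb C_+$, the square summable solution has the form
$$f_n^0(z)=C(z)\,(a_n^0)^{-1/2}\prod_{k=n_0}^{n-1}\zeta(\alpha_kz+\beta_k)\,(1+o(1)).$$
Here $\alpha_k,\beta_k$ are formed from the unperturbed coefficients. In view of (6.1), it follows that
$$a_n^0m^0_{n+1}(z)\to-\beta+i\sqrt{1-\beta^2}.$$

The norms $\eta_n=\|J_{n+1}-J_{n+1}^0\|$ tend to zero. The resolvent identity gives
$$|m_{n+1}-m^0_{n+1}|\le\frac{\eta_n}{\operatorname{Im}z}\big(\operatorname{Im}m_{n+1}\operatorname{Im}m^0_{n+1}\big)^{1/2}.$$
Thus the ratio $x_n=|m_{n+1}-m^0_{n+1}|/\operatorname{Im}m^0_{n+1}$ satisfies $x_n\le\eta_n(1+x_n)^{1/2}/\operatorname{Im}z$, and so $x_n\to0$.

Consequently, $M_n(z)/a_n\to-\beta+i\sqrt{1-\beta^2}$ for every $z\in\mathbb C_+$. Hence $a_nA_n^2\to(1-\beta^2)^{-1/2}$ and, by (2.4), $X_n\to(i,0)$. It remains to apply Theorem 4.4. ∎

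### 6.3. Discussion

Several ideas used above have earlier sources.

- Comparing Weyl functions in the hyperbolic metric, with a complex boundary condition, goes back to [6, 22].
- Lemma 3.2 is a counterpart, for arbitrary measures, of an estimate of Bessonov and Denisov [5]. For Szegő measures on the circle, they bound the mean oscillation of all Schur iterates by an entropy.
- Formulas (2.2) and (4.2) are a real-line version of Khrushchev's formula [14].
- The link between the phase of a Weyl solution and the integrated density of states is classical at leading order [13]. Here it holds with an additive error $o(1)$.
- The function $\Lambda_n$ plays the role of the $g$-function of the Riemann–Hilbert method [9].

Results of the type of Theorem 5.5 were obtained for classical weights in [4], under assumptions on the recurrence coefficients in [7], and on the unit circle in [10].

The formulas above have two limitations. They concern bounded values of the spectral parameter, so they say nothing about the turning points of the Plancherel–Rotach regime. Also, they identify the amplitude and the phase as spectral quantities rather than as elementary expressions in $a_n$, $b_n$ or $\tau$. Regularity conditions such as (1.2) allow one to compute these quantities in closed form. Theorem 1.1 shows that they are not needed for the asymptotic law itself.
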